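\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\YM}{\mathcal{Y}\!\mathcal{M}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\lead}{lt}
\DeclareMathOperator{\SU}{SU}

\title[Deforming the multicurve representation]{An analytic deformation of the multicurve representation of a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

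\begin{document}

\begin{abstract}
The mapping class group of a closed surface of genus at least two acts on the Hilbert space spanned by multicurves. We deform this action to a holomorphic family of bounded representations, parametrized by the open unit disc and unitary along the real and imaginary axes. Costantino and Martelli obtained such a family for surfaces with punctures.

The family comes from an explicit Plancherel formula for the Yang--Mills trace on the Kauffman skein algebra. We deduce that this trace is positive definite on closed surfaces for real parameters, and that the multicurve representation is joined to the $\SU(2)$-character variety representation by a path of unitary representations.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g\geqslant 2$, with no marked points. Let $\cM$ be the set of isotopy classes of multicurves on $\Sigma$, the empty one included. By permuting $\cM$, the mapping class group $\Mod(\Sigma)$ acts unitarily on $\cH=\ell^2(\cM)$; this is the \emph{multicurve representation}. For a surface with at least one puncture, Costantino and Martelli \cite{CM} placed the analogous representation at the centre of an analytic family over the open unit disc $\D$. Their construction rests on ideal triangulations, which a closed surface does not have. In this paper we do without punctures.

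\subsection{The analytic family}
For $A\neq0$ the Kauffman skein algebra $K_A(\Sigma)$ has $\cM$ as a basis. When $0<|A|<1$ it carries the $\Mod(\Sigma)$-invariant \emph{Yang--Mills trace} $\YM$ of Bullock, Frohman and Kania-Bartoszy\'nska \cite{BFK}. Let $(\cdot,\cdot)$ be the complex bilinear form on $\cH$ for which the standard basis $\{\delta_\gamma\}$ is orthonormal.

\begin{teo}\label{main:teo}
There are representations $\rho_A$, $A\in\D$, of $\Mod(\Sigma)$ by bounded operators on $\cH$ with the following properties.
\begin{enumerate}
\item For every mapping class $\varphi$, the map $A\mapsto\rho_A(\varphi)$ is holomorphic in the operator norm.
\item $\rho_0$ is the multicurve representation.
\item $\rho_A$ is unitary when $A^2$ is real.
\item For $A\neq0$ there is an equivariant linear injection $J_A\colon K_A(\Sigma)\to\cH$ with dense image such that $(J_A\alpha,J_A\beta)=\YM(\alpha\beta)$.
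\item The kernel of each $\rho_A$ is the centre of $\Mod(\Sigma)$.
\end{enumerate}
\end{teo}

With \cite[Theorem 1.1]{CM}, this gives an analytic family over $\D$ for every orientable surface of finite type and negative Euler characteristic.

\subsection{Positivity and the character variety}
On a punctured surface the positivity of $\YM$ is read off from an orthogonal basis of coloured spines. On a closed surface $\YM$ is an infinite series and coloured spines are linearly dependent. Theorem \ref{main:teo} nevertheless gives:

\begin{cor}\label{pos:cor}
If $A^2$ is real and $0<|A|<1$, the matrix $\big(\YM(\gamma\gamma')\big)_{\gamma,\gamma'\in\cM}$ is positive definite, and $\rho_A$ is isometric to the action on the resulting completion of $K_A(\Sigma)$.
\end{cor}

Let $X$ be the $\SU(2)$-character variety of $\Sigma$ with its symplectic measure.

\begin{cor}\label{path:cor}
There is a strongly continuous path $\{\rho'_A\}_{A\in[-1,0]}$ of unitary representations on $\cH$ such that $\rho'_0=\rho_0$ and $\rho'_{-1}$ is isometric to $L^2(X)$. On $(-1,0]$ its matrix entries are analytic and $\rho'_A$ is isometric to $\rho_A$.
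\end{cor}

The family of \cite{CM} also extends to the unit circle, where it meets the finite-dimensional quantum representations. We do not obtain such an extension. The next statement shows that our deformation is non-trivial, and that on a closed surface the trace underlying it cannot be continued past $\D$.

\begin{prop}\label{sharp:prop}
If $A^2$ is real and $0<|A|<1$, then $\rho_A$ is not isometric to $\rho_0$. If $\gamma$ is a non-separating curve, the unit circle is a natural boundary for the function $A\mapsto\YM(\gamma^2)/\YM(\emptyset)$.
\end{prop}

\subsection{The method and earlier work}
We use a pants decomposition in place of a triangulation. Along each of its curves we expand a skein in the standard modules of Graham and Lehrer \cite{GL}. This turns $\YM$ into an integral against an explicit infinite product (Theorems \ref{product:teo} and \ref{plancherel:teo}). The expansion is triangular in Dehn coordinates, like those of Charles--March\'e \cite{ChM} and Detcherry--Santharoubane \cite{DS}.

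The shape of this formula is predicted in physics. Our product is the integrand of the Schur index with line defects \cite{GKL}. That index is expected to agree with $q$-deformed Yang--Mills theory \cite{TW}, and the case $m=0$ of Theorem \ref{product:teo} is an identity of Gadde, Rastelli, Razamat and Yan \cite{GRRY}. For real parameters, Gaiotto and Teschner \cite{GT} conjecture that the Schur pairing is positive, and that it yields a canonical Hilbert space with a mapping class group action. Corollary \ref{pos:cor} proves the skein-theoretic form of this prediction for $\mathfrak{sl}_2$ and closed surfaces. For real parameters, the harmonic analysis of the annulus and of the pair of pants corresponds to that of the quantum Lorentz group, due to Buffenoir and Roche \cite{BR1,BR2}; see also \cite{VY}. We know of no earlier proof of Theorem \ref{main:teo} or of its two corollaries.

When $A^2$ is not real there is no positivity, and boundedness needs a separate argument. We derive an estimate for the annulus from the bounds on $6j$-symbols in \cite{FK,CM}, and pass from one curve to many with an averaging argument of Wermer \cite{W}.

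\subsection{Structure of the paper}
Section \ref{rep:sec} deduces Theorem \ref{main:teo} and Corollary \ref{pos:cor} from Proposition \ref{J:prop}. Section \ref{skein:sec} collects the skein theory that we need. We study the annulus in Section \ref{annulus:sec} and the pair of pants in Section \ref{pants:sec}, and prove Proposition \ref{J:prop} in Section \ref{closed:sec}. Corollary \ref{path:cor} and Proposition \ref{sharp:prop} are proved in Section \ref{last:sec}.

\section{The representations}\label{rep:sec}
In this section we build the family from maps $J_A$ whose existence is proved later. Throughout the paper, $x\lesssim y$ means that for each $r<1$ there is a constant $c$ with $x\leqslant cy$ whenever $0<|A|\leqslant r$. The constant may depend on surfaces, spines and mapping classes, but never on skeins or colours.

\subsection{Dehn coordinates}
Among the curves of Lickorish's generating set of Dehn twists \cite{FM} there are two disjoint meridians such that each curve of the set misses one of them. We fix a pants decomposition $\cP$ that contains these two meridians and consists of non-separating curves.

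For $m>0$ let $\Lambda_m$ be the circle of pairs $\lambda=(m,z)$ with $z=e^{i\vartheta}$, $\vartheta\in[0,2\pi]$. Define $\Lambda_0$ in the same way but with $z$ identified with $z^{-1}$, so that $\vartheta\in[0,\pi]$. Put $\tilde\lambda=(m,z^{-1})$ and $\Lambda_{\leqslant n}=\Lambda_0\sqcup\dots\sqcup\Lambda_n$. Let $\Lambda(\cP)$ be the disjoint union of the spaces $\prod_{e\in\cP}\Lambda_{m_e}$, over all $m=(m_e)$ with even sum around each pair of pants. It has a product measure $\nu_0$, with factors $d\vartheta/2\pi$ if $m_e>0$ and $\frac2\pi\sin^2\vartheta\,d\vartheta$ if $m_e=0$.

Dehn's theorem (see \cite[Section 2]{ChM}) parametrizes the multicurves $\gamma$ by such vectors $m=m(\gamma)$ of intersection numbers together with twists $\tau_e\in\Z$. If $m_e=0$, then $\tau_e\geqslant0$ counts the components parallel to $e$. Let $S_j$ be the Chebyshev polynomial with $S_j(z+z^{-1})=z^j+z^{j-2}+\dots+z^{-j}$. We identify $\cH$ with $L^2(\Lambda(\cP),\nu_0)$ by
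$$\delta_\gamma=\prod_{m_e>0}z_e^{\tau_e}\prod_{m_e=0}S_{\tau_e}(z_e+z_e^{-1})\quad\text{on the component }m(\gamma),$$
extended by zero elsewhere. Then $(f,f')=\int f(\tilde\lambda)f'(\lambda)\,d\nu_0$. Let $\cH_m$ be the subspace supported on the component $m$; the vectors $m$ are partially ordered coordinatewise.

If $\gamma$ consists of $j_i$ copies of pairwise non-isotopic curves $\gamma_i$, put $S_\gamma=\prod_iS_{j_i}(\gamma_i)$. These elements form a basis of $\C[\cM]$, and $\varphi S_\gamma=S_{\varphi\gamma}$.

\begin{prop}\label{J:prop}
There are linear maps $J_A\colon\C[\cM]\to\cH$, $A\in\D$, and a continuous nowhere vanishing function $\omega_A^{1/2}(\lambda)$ on $\D\times\Lambda(\cP)$, holomorphic in $A$, such that:
\begin{enumerate}
\item $J_AS_\gamma$ is holomorphic in $A$ and lies in $\omega_A^{1/2}\delta_\gamma+\bigoplus_{m<m(\gamma)}\cH_m$;
\item $J_0S_\gamma=\delta_\gamma$;
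\item $(J_A\alpha,J_A\beta)=\YM(\alpha\beta)$ for $A\neq0$, and $J_A\gamma$ has real coordinates if $A^2$ is real and $\gamma\in\cM$;
\item $\|J_A\varphi\alpha\|\lesssim\|J_A\alpha\|$ for each $\varphi\in\Mod(\Sigma)$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{main:teo} and Corollary \ref{pos:cor}}
By (1) each $J_A$ is injective. Let $N$ be the space of locally uniform limits of finite sums $\sum_if_i(A)J_A\gamma_i$ with $f_i$ holomorphic on $\D$. We claim that $N$ contains every holomorphic map $w\colon\D\to\cH_m$. By (1) and induction on $m$, it contains $\omega_A^{1/2}\delta_\gamma$ whenever $m(\gamma)=m$. The expansion of $\omega_A^{-1/2}w(A)$ in these $\delta_\gamma$ converges locally uniformly, which proves the claim. In particular each $J_A$ has dense image.

By (4) and (2), the rule $\rho_A(\varphi)J_A=J_A\varphi$ defines a representation by bounded operators, whose norms are locally bounded in $A$, and $\rho_0$ is the multicurve representation. For $w\in N$, the map $\rho_A(\varphi)w(A)$ is a locally uniform limit of sums $\sum_if_i(A)J_A\varphi\gamma_i$, so it is holomorphic. This applies to the constant maps $\delta_\gamma$. A locally bounded family of operators with holomorphic matrix entries is holomorphic in norm.

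If $A^2$ is real and non-zero, (3) shows that the hermitian product of $J_A\gamma$ and $J_A\gamma'$ is $\YM(\gamma\gamma')$. This gives unitarity and Corollary \ref{pos:cor}. Finally, $\rho_A(\varphi)$ is the identity exactly when $\varphi$ fixes every multicurve, that is, when $\varphi$ is central \cite{FM}. \qed

\section{The Kauffman bracket}\label{skein:sec}
This section fixes notation and recalls known material. From now on $0<|A|<1$ unless we say otherwise.

\subsection{The pairing}
Put $q=-A^2$. A trivial loop of colour $a$ has value $\Delta_a=q^{-a}+q^{2-a}+\dots+q^a$, and we write $\Delta=\Delta_1$. The theta graph has value $\theta(a,b,c)$. As in \cite{CM}, we choose the square roots $\sqrt{\Delta_a}\sim(i/A)^a$ and $\sqrt{\theta(a,b,c)}\sim(i/A)^{(a+b+c)/2}$ as $A\to0$, and put $q^{-1/2}=i/A$. At a crossing, the smoothing in which the lower strand turns right has coefficient $A$.

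Let $F$ be a compact oriented surface with finitely many marked boundary points. The relative skein module $\cS(F)$ of $F\times[0,1]$ has a basis of crossingless diagrams without contractible loops. Homeomorphisms of either orientation act linearly by permuting this basis. A point of colour $a$, written $(a)$, stands for $a$ points with the Jones--Wenzl projector $f_a$ attached.

Suppose that every component of $F$ has boundary, so that $F\times[0,1]$ is a union of handlebodies. Place $\alpha$ above $\beta$ and join their endpoints by vertical bands in $\partial F\times[0,1]$. The Kauffman bracket of the result in the double of $F\times[0,1]$ is a symmetric bilinear form $\langle\alpha,\beta\rangle_F$. Fusion and the sphere lemma give the following two facts; see \cite[Section 3]{BFK} and \cite[Section 6.3]{CM}.
\begin{itemize}
\item Let $\Gamma$ be a trivalent spine of $F$ with legs at the marked points. Multiply each admissible colouring of $\Gamma$ by $\sqrt{\Delta_a}$ for every inner edge of colour $a$ and by $1/\sqrt\theta$ for every vertex. The result is an orthonormal basis.
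\item \emph{The disc rule.} The bracket of a diagram drawn on the boundary of a handlebody is unchanged if we cut the handlebody along a disc and draw $\sum T\otimes T$ on the two copies of the disc, where $T$ runs over an orthonormal basis of its skein module.
\end{itemize}
Let $\|\cdot\|_\Gamma$ be the $\ell^2$ norm in the basis given by $\Gamma$. Then
\begin{equation}\label{dual:eq}
\|\beta\|_\Gamma=\sup\{|\langle\alpha,\beta\rangle|:\|\alpha\|_\Gamma\leqslant1\}.
\end{equation}

When an edge of colour $c$ is flipped to an edge of colour $f$, the change of basis is given by the renormalized $6j$-symbols $\left\{\begin{smallmatrix}a&b&c\\d&e&f\end{smallmatrix}\right\}$, which are holomorphic on $\D$. We use the following result, which builds on \cite{FK}.

\begin{teo}[{\cite[Corollaries 4.6 and 4.7, proof of Lemma 2.11]{CM}}]\label{6j:teo}
Let $C_1\geqslant C_2\geqslant C_3$ be the numbers $a+d$, $b+e$, $c+f$ in decreasing order. Then
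$$\left|\begin{Bmatrix}a&b&c\\d&e&f\end{Bmatrix}\right|\lesssim|A|^{\frac12(C_1-C_2)(C_1-C_3)+C_1-c-f}.$$
The symbol equals $1$ at $A=0$ if $c+f=\max\{a+d,b+e\}$. As a matrix in $c$ and $f$ it has operator norm $\lesssim1$.
\end{teo}

So $\|\cdot\|_{\Gamma'}\lesssim\|\cdot\|_\Gamma$ when $\Gamma$ and $\Gamma'$ are related by flips.

Let $F^\circ$ be $F$ minus a disc, and let $s_h$ be the new boundary curve with colour $h$. For $F=\Sigma$ the trace of \cite{BFK} is given by $\YM(\alpha\beta)=\langle\alpha,\beta\rangle_\Sigma$, where by definition
\begin{equation}\label{YM:eq}
\langle\alpha,\beta\rangle_F=\sum_{h\geqslant0}\Delta_h\langle\alpha,s_h\beta\rangle_{F^\circ}.
\end{equation}
The proof of Theorem \ref{plancherel:teo} shows again that this series converges and does not depend on how $\alpha,\beta$ are moved off the disc. It is invariant because every mapping class can be made to preserve the disc.

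If $F$ has boundary, \eqref{YM:eq} is an identity with finitely many non-zero terms. To see this, apply the disc rule along an arc from the new boundary circle to an old one. By the fusion identity, the sum over $h$ just slides the strands that cross the arc over the missing disc.

\subsection{The tube category and gluing}
Let $\cT(n,n')$ be the skein module of an annulus with $n$ points on its source circle and $n'$ on its target circle. Stacking makes these spaces into a category $\cT$, which acts on $\cS(F)$ at each boundary circle. We write $x^*$ for the reflection of $x$ in the core circle, $\tilde x$ for its reflection in a fixed radial segment (the \emph{seam}), and $x^\vee=(\tilde x)^*$. Then $\langle x\alpha,\beta\rangle=\langle\alpha,x^*\beta\rangle$. Gluing two boundary circles imposes exactly the relations that identify the action of $x$ on one side with that of $x^\vee$ on the other.

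Let $\iota\colon(d)\to(a,c)$ be the trivalent vertex multiplied by $\sqrt{\Delta_d}/\sqrt{\theta(a,c,d)}$, and let $\iota^*$ be its reflection. Thus $\iota^*\iota=1$ and $\sum_d\iota\iota^*=1$. An orthonormal basis $\{x_{c,d}\}$ of $\cT((a),(b))$ is obtained from the morphisms
$$\frac{\sqrt{\Delta_c}}{\sqrt{\Delta_d}}\,\iota\iota^*\colon(a,c)\to(d)\to(c,b)$$
by joining the two ends of colour $c$ across the seam. Attaching coloured trees to the two legs gives an orthonormal basis $\cB(n,n')$ of $\cT(n,n')$. For an element $x$ of this basis, $|x|$ denotes the colour $c$. For fixed $n,n'$ the number of $x$ with given $|x|$ is bounded.

\begin{lemma}\label{glue:lemma}
Let $F'$ be $F$ cut along a simple closed curve $e$. Let $\alpha,\beta\in\cS(F)$ be glued from $\alpha',\beta'\in\cS(F')$, which have respectively $n$ and $n'$ points on each copy of $e$. Then
$$\langle\alpha,\beta\rangle_F=\sum_{h\geqslant0}\ \sum_{x\in\cB(n,n'),\,|x|=h}\langle(x\otimes\tilde x)\alpha',\beta'\rangle_{F'}.$$
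\end{lemma}
\begin{proof}
In \eqref{YM:eq}, centre the missing disc on $e$, and apply the disc rule to $(e\cap F^\circ)\times[0,1]$. This square has $n$ points on top, $n'$ at the bottom and a point of colour $h$ on each vertical side. Cutting along it produces $F'\times[0,1]$. On the two copies of the square, the two halves of $s_h$ close a basis element $T$ to $x/\sqrt{\Delta_h}$ and $\tilde x/\sqrt{\Delta_h}$ with $|x|=h$.
\end{proof}

\section{The annulus}\label{annulus:sec}
We introduce the Fourier transform on $\cT$ and bound it from both sides, uniformly in the boundary colours.

\subsection{Standard modules}
Let $t\in\cT(n,n)$ move every strand one step to the right, so that $t^\vee=t$ and $t^*=\tilde t=t^{-1}$. Let $L$ and $R$ be the core circle lying over and under the identity diagram. Both commute with all morphisms. Modulo diagrams that factor through fewer than $n$ points,
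\begin{equation}\label{LR:eq}
L\equiv A^nt+A^{-n}t^{-1},\qquad R\equiv A^{-n}t+A^nt^{-1}.
\end{equation}
For $n=0$ we read $t+t^{-1}$ as the core circle, and allow only symmetric Laurent polynomials in $t$.

For $\lambda=(m,z)$, the \emph{standard module} $W_\lambda=\bigoplus_nW_\lambda(n)$ of \cite{GL} is generated by a vector $v\in W_\lambda(m)$, subject to $\cT(m,k)v=0$ for $k<m$ and $f(t)v=f(z)v$. We denote the action by $\pi_\lambda$. The space $W_\lambda(m+2k)$ has a basis of $\binom{m+2k}k$ vectors $uv$. Here $u$ runs over the diagrams made of $m$ through strands and $k$ cups, taken modulo precomposition with powers of $t$.

By \eqref{LR:eq}, $L$ and $R$ act on $W_\lambda$ as the scalars $A^mz+A^{-m}z^{-1}$ and $A^{-m}z+A^mz^{-1}$. We therefore regard polynomials in $L,R$ as functions of $\lambda$. Put $\xi_k=A^{2k}+A^{-2k}$ and $p_k=\xi_kLR-L^2-R^2+4-\xi_k^2$. Then
\begin{equation}\label{pk:eq}
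p_k(m,z)=(\xi_k-\xi_m)(z^2+z^{-2}-\xi_k),
\end{equation}
and $p_k\equiv0$ in $\cT(k,k)$. If $k\neq0,m$, then $p_k$ has no zero on $\Lambda_m$.

\begin{lemma}\label{simple:lemma}
The module $W_\lambda$ is simple for $|z|=1$. The polynomials in $L,R$ are dense in $C(\Lambda_{\leqslant n})$.
\end{lemma}
\begin{proof}
The lowest non-zero level of a proper non-zero submodule would be some $k>m$, and $p_k$ would kill that level. This contradicts \eqref{pk:eq}.

On a single $\Lambda_m$ the polynomials in $L,R$ give all Laurent polynomials in $z$ (all symmetric ones if $m=0$). Multiplying by $p_1\cdots p_n$, we approximate every function supported on $\Lambda_0$. Omitting the factor $p_m$ and correcting on $\Lambda_0$, we approximate every function supported on $\Lambda_m$.
\end{proof}

So for $|z|=1$ the symmetric form on $W_\lambda$ defined by $[v,v]=1$ and $[xw,w']=[w,x^\vee w']$ is non-degenerate. The reflection $w=uv\mapsto\tilde w=\tilde uv$ maps $W_{\tilde\lambda}$ to $W_\lambda$ and preserves these forms.

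\subsection{A model with weights}
We realize $W_\lambda$ in the twisted XXZ chain, as in \cite{MS}. Following \cite{KR}, we obtain its Clebsch--Gordan coefficients as limits of $6j$-symbols.

Let $\sF(a)$ have basis $\se_k$, where the \emph{weight} $k$ runs over $-a,-a+2,\dots,a$, and put $\sF(a_1,\dots,a_n)=\bigotimes_i\sF(a_i)$. Given a large colour $H$, identify $\se_{k_1}\otimes\dots\otimes\se_{k_n}$ with the composition of vertices $\iota$
$$(H+k_1+\dots+k_n)\to(H,a_1,\dots,a_n)$$
whose intermediate colours are the $H+k_1+\dots+k_i$. A planar morphism $f$ acts on these trees, through $1\otimes f$, by a weight-preserving matrix. For $f=\iota$ the entries are renormalized $6j$-symbols, and for $\iota^*$ we get the transpose.

In the explicit formula for these symbols \cite[Sections 3.3 and 4]{CM}, the number of summands, their signs and their orders at $A=0$ are independent of $H$. The colour $H$ enters only through square roots of products $\prod_{i\leqslant H+j}(1-A^{4i})$. Hence the entries converge locally uniformly on $\D$ as $H\to\infty$. The limit is insensitive to shifts of $H$, so it is a monoidal functor $\sF$. It sends the cup of colour $1$ to $q^{-1/2}\se_1\otimes\se_{-1}+q^{1/2}\se_{-1}\otimes\se_1$, and the cap to the transpose.

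Cutting an annular diagram along the seam gives a planar morphism $f\colon Y\otimes Z\to Z\otimes Y'$. Let the diagram act by the partial trace of $\sF(f)$ over $\sF(Z)$, where weight $k$ is counted with the factor $z^{-k}$. By cyclicity of the trace, this makes the vectors of weight $m\geqslant0$ into a $\cT$-module. The vector $\se_1^{\otimes m}$ satisfies the relations of $v$. For $|z|=1$, simplicity and a dimension count identify this module with $W_{m,z}$.

An element $x\in\cT((a),(b))$ thus sends $\se_m$ to $\hat x(m,z)\se_m$ for a scalar $\hat x(m,z)$. We set $\hat x(m,z)=0$ unless $m$ is a weight of both $\sF(a)$ and $\sF(b)$. We have
\begin{equation}\label{hat:eq}
\hat x_{c,d}(m,z)=\frac{\sqrt{\Delta_c}}{\sqrt{\Delta_d}}\sum_{k=-c,-c+2,\dots,c}G_1G_2\,z^{-k},
\end{equation}
where $G_1$ is the coefficient of $\se_m\otimes\se_k$ in $\sF(\iota)\se_{m+k}$ for $\iota\colon(d)\to(a,c)$, and $G_2$ is that of $\se_k\otimes\se_m$ for $\iota\colon(d)\to(c,b)$. By Theorem \ref{6j:teo} all entries of $\sF(\iota)$ are $\lesssim1$ in modulus. So for fixed $A,n,n'$, the entries of $\pi_\lambda(x)$ with $x\in\cB(n,n')$ are Laurent polynomials of degree at most $|x|$ with bounded coefficients.

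\subsection{The Plancherel formula}
Define a complex measure $d\mu=\mu_m(z)\,d\vartheta/2\pi$ on $\bigsqcup_m\Lambda_m$ by
$$\mu_m(z)=q^{-m}(1-A^{2m}z^2)(1-A^{2m}z^{-2})=(-1)^m(\xi_m-z^2-z^{-2}).$$

\begin{prop}\label{annulus:prop}
For $x,y\in\cT(n,n')$ we have $\langle x,y\rangle=\int\Tr\pi_\lambda(x^*y)\,d\mu$.
\end{prop}
\begin{proof}
We may assume $x=1$. Both sides depend only on the closure of $y$ in the torus that bounds the thickened annulus. The skein module of the torus is spanned by the Chebyshev elements $(r,p)_T$, $r\geqslant0$, of \cite{FG}, where $r$ counts intersections with the seam.

In the weight model, the series $\sum_{m\in\Z}w^m\Tr\pi_{m,z}(y)$ is a sum over orientations of loops. A trivial loop contributes $\Delta$. An essential loop of class $(r,p)$ has turning number zero and contributes $z^rw^p+z^{-r}w^{-p}$. The same expression is then the value of $(r,p)_T$ for all $(r,p)$. So the right-hand side is the constant term of $z^r\mu_{|p|}(z)$.

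The product-to-sum formula of \cite{FG} gives, by induction on $r$, that the image of $(r,p)_T$ in the solid torus is $(-1)^pA^{-pr}(A^{-2p}S_r-A^{2p}S_{r-2})$, evaluated at the core, where $S_{-1}=0$ and $S_{-2}=-1$. The left-hand side is the coefficient of $S_0$. Both sides equal $(-1)^p\xi_p$ for $r=0$, equal $-(-1)^p$ for $r=2$, and vanish otherwise.
\end{proof}

\subsection{Estimates}
Let $\|\cdot\|$ be the $\ell^2$ norm in the basis $\{x_{c,d}\}$.

\begin{prop}\label{riesz:prop}
For $x\in\cT((a),(b))$ we have $\|x\|^2\lesssim\int|\hat x|^2\,d|\mu|\lesssim\|x\|^2$.
\end{prop}
\begin{proof}
The bases $\{x_{c,d}^*\}$ and $\{x_{c,d}\}$ of $\cT((b),(a))$ differ by a flip, so $\|y^*\|\lesssim\|y\|$. Hence the first inequality follows from the second, by \eqref{dual:eq}, Proposition \ref{annulus:prop} and Cauchy--Schwarz.

For the second inequality we estimate the terms of \eqref{hat:eq}. Introduce the integers $j=d-c$ and
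$$s_1=\tfrac{|j+m|}2,\quad s_2=\tfrac{|j-m|}2,\quad y_1=a-c+k+\tfrac{m-j}2,\quad y_2=b-c-k-\tfrac{m+j}2.$$
In the symbol that tends to $G_1$, the sums of opposite colours are $H+d+m$ (the flipped pair), $H+c$ and $H+a+m+k$. Up to a common shift these are $\frac{j+m}2$, $-\frac{j+m}2$, $y_1$. For $G_2$ they are $H+d+k$, $H+c+m+k$ and $H+b$, that is $\frac{j-m}2$, $-\frac{j-m}2$, $y_2$ up to a shift. Put
$$Q(y,s)=\begin{cases}\frac12(y^2-s^2)+y-s&\text{if }y\geqslant s,\\ s(s-y)&\text{if }y\leqslant s.\end{cases}$$
Then $Q\geqslant0$, and $Q(y,s)\geqslant|y-s|$ unless $s=0>y$. Theorem \ref{6j:teo} gives
\begin{equation}\label{G:eq}
|G_1|\lesssim|A|^{Q(y_1,s_1)+s_1-\frac{j+m}2},\qquad|G_2|\lesssim|A|^{Q(y_2,s_2)+s_2-\frac{j-m}2}.
\end{equation}
Since $|\mu_m|\leqslant4|A|^{-2m}$, we consider the matrix $M=A^{-m}\sqrt{\Delta_c}\,G_1G_2/\sqrt{\Delta_d}$, with rows $(m,k)$ and columns $(c,d)$. Its entries satisfy
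$$|M|\lesssim|A|^{Q(y_1,s_1)+Q(y_2,s_2)+(s_1+s_2-m)},\qquad s_1+s_2=\max\{|j|,m\}.$$
A row is determined by $m$ and $y_1-y_2=a-b+2k+m$. A column is determined by $j$ and $y_1+y_2=a+b-c-d$. We split $M$ into three parts, and use the fact that a matrix with bounded absolute row and column sums is bounded on $\ell^2$.

\emph{Entries with $s_1,s_2>0$.} The exponent is at least $|y_1-s_1|+|y_2-s_2|+(s_1+s_2-m)$. Fix the three integers $y_1-s_1$, $y_2-s_2$ and $s_1+s_2-m$. In a given column they determine $s_1+s_2$, then $m$, then $k$. In a given row they determine $s_1+s_2$ and $s_1-s_2$, then $y_1+y_2$, and $j$ up to two choices. So the row and column sums are $\lesssim1$.

\emph{Entries with exactly one $s_i$ zero.} Suppose $s_1=0$; the other case is symmetric. Then $m=-j=s_2$ and the exponent is at least $|y_2-s_2|$. The integer $y_2-s_2$ determines the entry within a row or a column, so the sums are again $\lesssim1$.

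\emph{Entries with $m=j=0$.} Here we need the zeros of $\mu_0$. Fix $r<r'<1$ and put $\varepsilon=r/r'$. We claim that for $|A|\leqslant r$, uniformly in the colours,
\begin{equation}\label{plateau:eq}
G_i=\mathbf 1_{y_i\leqslant0}+O(\varepsilon^{|y_i|}).
\end{equation}
For $y_i>0$ this follows from \eqref{G:eq}. For $y_i\leqslant0$, Theorem \ref{6j:teo} gives $G_i=1$ at $A=0$. If we let $d$ vary and keep the other parameters fixed, then $\sum_dG_i^2=1$. By \eqref{G:eq}, each term with $d\neq c$ vanishes at $A=0$ to order at least $|y_i|$, where $y_i$ is the value at $d=c$. Hence so does $G_i-1$ for $d=c$. This function is uniformly bounded on $|A|\leqslant r'$, and the Schwarz lemma gives \eqref{plateau:eq}.

Consequently $G_1G_2=\mathbf 1_{b-c\leqslant k\leqslant c-a}+O(\varepsilon^{|y_1|}+\varepsilon^{|y_2|})$. The error has bounded row and column sums, because each $y_i$ determines the entry within a row or a column. The main term contributes $\sum_{b-c\leqslant k\leqslant c-a}z^{-k}$ to $\hat x_{c,c}$, with $k$ increasing in steps of two. Now $|\mu_0|=|z-z^{-1}|^2$, and after multiplication by $z-z^{-1}$ this sum becomes $z^{c-b+1}-z^{a-c-1}$ or zero. The corresponding operator has norm at most $2$.
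\end{proof}

\section{The pair of pants}\label{pants:sec}
We now diagonalize the pairing on a pair of pants $P$ and compute its density. In this section $m,z,\lambda,x$ denote triples indexed by the boundary circles $\partial_1,\partial_2,\partial_3$, and $W_\lambda$, $\pi_\lambda$, $v$, $\mu$ denote the corresponding products. The sum $|m|=m_1+m_2+m_3$ is even.

\subsection{Leading terms}
Let $\cS(P;m)$ be the skein module with $m_i$ points on $\partial_i$. Choose a crossingless diagram $Y_m$ made of arcs that are not boundary-parallel. By Dehn's classification, the quotient of $\cS(P;m)$ by the diagrams containing a boundary-parallel arc is freely generated by $Y_m$ over the Laurent polynomials in $t_1,t_2,t_3$ (symmetric in $t_i$ when $m_i=0$). We write $\lead(\alpha)=f(z)$ if $\alpha$ has class $f(t)Y_m$.

For $|z_i|=1$ define $\Phi_\lambda\colon\cS(P;n)\to W_\lambda(n)$ by
$$[uv,\Phi_\lambda\alpha]=\lead(u^\vee\alpha)(z),\qquad u\in\textstyle\bigotimes_i\cT(m_i,n_i).$$
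These maps commute with the three actions of $\cT$, and $\Phi_\lambda Y_m=v$. Every family of maps that commutes with the three actions is a multiple of $\Phi_\lambda$. Indeed, by non-degeneracy it is determined by its restriction to level $m$, where it factors through $\lead$. We put $\tilde\Phi_\lambda\alpha=(\Phi_{\tilde\lambda}\alpha)^\sim\in W_\lambda$.

\subsection{The density}

\begin{lemma}\label{decay:lemma}
Fix $A$, $\alpha\in\cS(P;n)$ and $\beta\in\cS(P;n')$. For $x_i\in\cB(n_i,n_i')$ we have $\langle x\alpha,\beta\rangle=O(|A|^{2h})$, where $h=\max_i|x_i|$. The same holds if some $x_i$ are replaced by $\tilde x_i$.
\end{lemma}
\begin{proof}
We evaluate a fixed graph on the boundary of $P\times[0,1]$. Its colours are bounded except along the three cycles of the $x_i$. Up to a bounded factor, the vertices on these cycles are normalized like $\iota$. Apply the disc rule along two arcs that join $\partial_3$ to $\partial_1$ and to $\partial_2$. The result vanishes unless all colours on the cycles are $h+O(1)$.

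In that case we get a bounded number of planar graphs, in which the three cycles have merged into one. If all vertices on this cycle are normalized like $\iota$, each of the two discs leaves a factor $O(|\Delta_h|^{-1})$. Cut the cycle open at an edge of colour $c$. The value of the graph is $\Delta_c$ times a scalar endomorphism of $(c)$. Applying $\sF$ expresses this scalar as a sum of a bounded number of bounded terms, one for each choice of weights on the edges of bounded colour. The total is $O(|\Delta_h|^{-1})$.
\end{proof}

It follows that the series
$$C(\lambda)=\sum_x\langle xY_m,Y_m\rangle\,\pi_\lambda(x)\big|_{W_\lambda(m)},\qquad x_i\in\cB(m_i,m_i),$$
defines for each $m$ a holomorphic function of $z$ on
$$\Omega=\Big\{z:\textstyle\prod_i\max\{|z_i|,|z_i|^{-1}\}<|A|^{-2}\Big\}.$$

\begin{lemma}\label{pants:lemma}
For $|z_i|=1$, the operator $I_\lambda(\alpha,\beta)=\sum_x\langle x\alpha,\beta\rangle\pi_\lambda(x)$ is given by
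$$I_\lambda(\alpha,\beta)w=C(\lambda)\,[\tilde\Phi_\lambda\alpha,w]\,\Phi_\lambda\beta.$$
It is unchanged if reflected bases are used at some boundary circles. The function $C$ does not depend on the choice of $Y_m$, it satisfies $C(\tilde\lambda)=C(\lambda)$, and
\begin{equation}\label{pants:eq}
\langle\alpha,\beta\rangle=\int C(\lambda)\,[\tilde\Phi_\lambda\alpha,\Phi_\lambda\beta]\,d\mu.
\end{equation}
\end{lemma}
\begin{proof}
The series converges uniformly. By Proposition \ref{annulus:prop}, whichever bases are used,
$$\langle y\alpha,\beta\rangle=\int\Tr\big(\pi_\lambda(y^*)I_\lambda(\alpha,\beta)\big)\,d\mu\quad\text{for all }y.$$
This property characterizes the continuous function $I_\lambda$. Indeed, multiplying $y^*$ by polynomials in the $L_i,R_i$ localizes the integral, by Lemma \ref{simple:lemma}, and the operators $\pi_\lambda(u'u^\vee)$ span all linear maps $W_\lambda(n')\to W_\lambda(n)$.

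Therefore $I_\lambda(y\alpha,y'\beta)=\pi_\lambda(y')I_\lambda(\alpha,\beta)\pi_\lambda(y^*)$. The uniqueness of $\Phi_\lambda$, applied in each variable, gives the formula for $I_\lambda$, with constant $I_\lambda(Y_m,Y_m)=C(\lambda)$. Taking $y=y'=t_i$ shows that $C$ is independent of $Y_m$. Formula \eqref{pants:eq} is the case $y=1$ of the characterization. It determines $C$ by the same localization, so the symmetry of the pairing gives $C(\tilde\lambda)=C(\lambda)$.
\end{proof}

\subsection{The product formula}
Write $(y)_\infty=\prod_{j\geqslant0}(1-A^{4j}y)$. For $\epsilon\in\{\pm1\}^3$ put $z^\epsilon=\prod_iz_i^{\epsilon_i}$ and $\epsilon\cdot m=\sum_i\epsilon_im_i$.

\begin{teo}\label{product:teo}
There is a nowhere vanishing holomorphic function $\kappa$ on $\D$, with $\kappa(0)=1$ and $\kappa(A)>0$ for real $A^2$, such that
$$C(m,z)=\kappa(A)\,q^{|m|/2}\,\frac{\prod_{i=1}^3(A^{2m_i+4}z_i^2)_\infty(A^{2m_i+4}z_i^{-2})_\infty}{\prod_{\epsilon\in\{\pm1\}^3}(-A^{2+|\epsilon\cdot m|}z^\epsilon)_\infty}.$$
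\end{teo}

The proof uses a difference equation. Put $w_m(z)=C(m,z)\prod_i\mu_{m_i}(z_i)$ and
$$m'=m+(1,1,0),\quad z'=(Az_1,Az_2,z_3),\quad u_i=A^{m_i}z_i,\quad\zeta=z_1'z_2'/z_3'.$$
Let $B=(1+A^{-2k}\zeta)(1+A^{2k}\zeta^{-1})$ if $m_3-m_1-m_2=2k>0$, and $B=1$ otherwise. Finally, let
$$\eta(u_1,u_2)=-\frac{u_3+u_3^{-1}+A^2u_1u_2+(A^2u_1u_2)^{-1}}{(u_1-u_1^{-1})(u_2-u_2^{-1})}=\frac{(1+A^2u_1u_2u_3)(1+A^2u_1u_2u_3^{-1})}{q\,(1-u_1^2)(1-u_2^2)}.$$

\begin{lemma}\label{shift:lemma}
If $z,z'\in\Omega$, then $B\,w_{m'}(z')=\eta(u_1,u_2)\,w_m(z)$.
\end{lemma}
\begin{proof}
Let $\sigma$ be an arc from $\partial_1$ to $\partial_2$ that avoids the marked points. Let $D,D'\colon\cS(P;m)\to\cS(P;m')$ lay $\sigma$ over and under a diagram, respectively. Let $E$ close the two new endpoints with a copy of $\sigma$ above everything else, framed so that $ED=\Delta$. An arc under $\alpha$ lies over $\beta$, so
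\begin{equation}\label{adj:eq}
\langle D'\alpha,\beta\rangle=\langle\alpha,E\beta\rangle.
\end{equation}

For $i=1,2$, let $X_i$ carry the new strand once around $\partial_i$, in the direction of $t$ and above the other strands. Put $U_i=A^{-1}X_i$. Resolving one crossing gives
\begin{equation}\label{U:eq}
DL_i=(U_i+U_i^{-1})D,\qquad L_iD=(A^2U_i+A^{-2}U_i^{-1})D,
\end{equation}
while $D$ commutes with $R_1,R_2,R_3,L_3$.

\emph{Leading terms.} Only one smoothing of $X_i$ has no returning arc, and it gives $X_i\equiv A^{m_i}t_i$. So $U_i$ multiplies leading terms by $A^{m_i-1}z_i'=u_i$. In the same way $Dt_i\equiv A^{-1}t_iD$ if $m_i>0$. With \eqref{U:eq} for the case $m_i=0$, this gives
$$\lead(D\alpha)(z')=\lead(DY_m)(z')\,\lead(\alpha)(z).$$
If $m_3\leqslant m_1+m_2$, choose $Y_m$ disjoint from $\sigma$ and $Y_{m'}=Y_m\cup\sigma$. Otherwise choose $Y_m$ so that $\sigma$ crosses only its $k$ arcs from $\partial_3$ to itself, once each. Then every mixed smoothing has a boundary-parallel arc. Take for $Y_{m'}$ the smoothing of $DY_m$ with coefficient $A^k$; the opposite smoothing is $t_1t_2t_3^{-1}Y_{m'}$. So $\lead(DY_m)=A^k+A^{-k}\zeta$ and $\lead(D'Y_m)=A^{-k}+A^k\zeta$. In both cases
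$$\lead(D'Y_m)(z'^{-1})\,\lead(DY_m)(z')=B.$$

\emph{Closing the arc.} The operator $EX_i^{\pm1}D$ lays over a diagram a curve parallel to $\partial_i$ with one curl. The two curls are opposite and $E(U_i+U_i^{-1})D=\Delta L_i$, which forces $EX_i^{\pm1}D=-A^{\pm3}L_i$. The operator $EX_1X_2^{-1}D$ lays over it a curve parallel to $\partial_3$ with two opposite curls. Thus
$$ED=\Delta,\quad EU_1D=-A^2L_1,\quad EU_2^{-1}D=-A^{-2}L_2,\quad EU_1U_2^{-1}D=L_3.$$
We deduce that for every Laurent polynomial $h$,
\begin{equation}\label{E:eq}
E\,h(U_1,U_2)\,D=\sum_{\epsilon_1,\epsilon_2=\pm1}(\eta h)(u_1^{\epsilon_1},u_2^{\epsilon_2}),
\end{equation}
where the right-hand side is read as a polynomial in $L_i=u_i+u_i^{-1}$. Indeed, by \eqref{U:eq} both sides are linear over $\C[u_1+u_1^{-1},u_2+u_2^{-1}]$, and they agree on the basis $1,u_1,u_2^{-1},u_1u_2^{-1}$.

\emph{Comparison.} Let $\Pi_m$ be the product of the $p_l(L_i,R_i)$ over all $i$ and all $0\leqslant l<m_i$ with $l\equiv m_i\pmod 2$. By \eqref{pk:eq} it kills the lower components in \eqref{pants:eq}. So for $\beta\in\Pi_m\cS(P;m)$,
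$$\langle\alpha,\beta\rangle=2^{-\#\{i\,:\,m_i=0\}}\CT\big(w_m(z)\lead(\alpha)(z^{-1})\lead(\beta)(z)\big),$$
where $\CT$ is the constant term of a Laurent series. We apply this to both sides of \eqref{adj:eq}, with $\alpha=Y_m$ and $\beta=\Pi_{m'}h(U_1,U_2)D\,\Pi_mf(t_3)Y_m$.

To compute $E\beta$, use \eqref{U:eq} to replace $L_1,L_2$ in $\Pi_{m'}$ by $A^2U_i+A^{-2}U_i^{-1}$, and then apply \eqref{E:eq}. In the term indexed by $(\epsilon_1,\epsilon_2)$, the factors of $\Pi_{m'}$ at $\partial_i$ are evaluated at $(m_i+\epsilon_i,A^{\epsilon_i}z_i)$. If $m_i>0$, they vanish for $\epsilon_i=-1$. If $m_i=0$, the two signs are exchanged by $z_i\mapsto z_i^{-1}$ and contribute equally, which cancels the factor $\frac12$. Therefore \eqref{adj:eq} reads
$$\CT\Big(\big(B\,w_{m'}(z')-\eta\,w_m(z)\big)\,\Pi_{m'}(m',z')\,\Pi_m(m,z)\,h(u_1,u_2)f(z_3)\Big)=0.$$
The product $\eta w_m$ is holomorphic on $\Omega$, because $1-u_i^2$ divides $\mu_{m_i}$. So all the series converge near $|z_1|=|z_2|=|A|^{-1/2}$, $|z_3|=1$. Both factors $\Pi$ are non-zero Laurent polynomials. The polynomials $h$ and $f$ are arbitrary, except that $f$ is symmetric when $m_3=0$, in which case all other factors are symmetric in $z_3$ too. The lemma follows.
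\end{proof}

\begin{proof}[Proof of Theorem \ref{product:teo}]
Let $C^0$ be the right-hand side without $\kappa$. It has no zeros or poles in $\Omega$. We check that $w_m^0=C^0\prod_i\mu_{m_i}$ satisfies the equation of Lemma \ref{shift:lemma}.

In the quotient $w^0_{m'}(z')/w_m^0(z)$, the power of $q$ and the numerator give $q^{-1}(1-u_1^2)^{-1}(1-u_2^2)^{-1}$. The sign $\epsilon=(1,1,1)$ gives $1+A^2u_1u_2u_3$. If $m_3\leqslant m_1+m_2$, the only other contribution is $1+A^2u_1u_2u_3^{-1}$, from $\epsilon=(1,1,-1)$. Otherwise the only other contribution is $(1+A^{2k}\zeta^{-1})^{-1}$, from $\epsilon=(-1,-1,1)$, and $A^2u_1u_2u_3^{-1}=A^{-2k}\zeta$. In both cases the quotient is $\eta/B$.

Let $c_m(j)$, $j\in\Z^3$, be the Laurent coefficients of $C/C^0$ on $\Omega$. We have shown that $A^{j_1+j_2}c_{m'}(j)=c_m(j)$. Also $c_m(-j)=c_m(j)$ for all $m$, since $C(\tilde\lambda)=C(\lambda)$. Hence $c_m(j)=0$ unless $j_1+j_2=0$. By permuting the boundary circles we get $c_m(j)=0$ unless $j=0$. The constant $c_m(0)$ is unchanged when we add $(1,1,0)$, $(1,0,1)$ or $(0,1,1)$ to $m$, so it is a number $\kappa(A)$ independent of $m$.

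Finally, $1=\langle\emptyset,\emptyset\rangle=\kappa(A)\int C^0(0,z)\,d\mu$. The integral is holomorphic on $\D$, equals $1$ at $A=0$, and is positive for real $A^2$. The equation shows that it never vanishes.
\end{proof}

\section{The closed surface}\label{closed:sec}
We glue the pairs of pants together and prove Proposition \ref{J:prop}.

\subsection{The transform}
Let $F$ be $\Sigma$, or $\Sigma$ cut along a curve of $\cP$. Give a label $\lambda_e$ to every curve of $\cP$ inside $F$ and to every boundary circle. Cut a skein $\alpha$ into pieces $\alpha_P$, and contract $\bigotimes_P\Phi_{\lambda_P}\alpha_P$ with the form $[\cdot,\cdot]$ along each interior curve. Since $[xw,w']=[w,x^\vee w']$, the result $\Phi_\lambda\alpha$ depends only on $\alpha$. It lies in the tensor product of the boundary modules, and is a number if $F=\Sigma$. Under $\Phi$ the operators $L_e,R_e$ become multiplication by the corresponding functions of $\lambda_e$. Define $\tilde\Phi$ as before, and put
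$$d\nu=\prod_PC(\lambda_P)\prod_ed\mu(\lambda_e).$$

\begin{teo}\label{plancherel:teo}
We have $\langle\alpha,\beta\rangle_F=\int[\tilde\Phi_\lambda\alpha,\Phi_\lambda\beta]\,d\nu$. In particular, on $\Sigma$,
$$\YM(\alpha\beta)=\int_{\Lambda(\cP)}\Phi_{\tilde\lambda}(\alpha)\,\Phi_\lambda(\beta)\,d\nu.$$
\end{teo}
\begin{proof}
Iterating Lemma \ref{glue:lemma} gives a sum of products of pairings on pants, with $x_e$ and $\tilde x_e$ inserted on the two sides of each interior curve $e$. The sum converges absolutely by Lemma \ref{decay:lemma}.

Let the two sides carry independent elements $x$ and $\tilde y$, and insert the Kronecker symbol $\langle\tilde x,\tilde y\rangle=\int\Tr\pi_\lambda(x^\vee\tilde y)\,d\mu$. At a boundary circle insert $1=\sum_x\big(\int\Tr\pi_\lambda(x)\,d\mu\big)x$. Since $\pi_\lambda(x)$ grows at most linearly in $|x|$, we may sum under the integral sign. The integrand is then a contraction of the operators $I_{\lambda_P}(\alpha_P,\beta_P)$, which Lemma \ref{pants:lemma} describes. For $I=[a,\cdot\,]b$ and $I'=[a',\cdot\,]b'$ we have $\Tr(I^\vee I')=[a,a'][b,b']$. So the contraction is $\prod_PC(\lambda_P)\,[\tilde\Phi_\lambda\alpha,\Phi_\lambda\beta]$.
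\end{proof}

On $\Sigma$ the powers of $q$ in $C$ and in $\mu$ cancel, and $d\nu=\omega_A\,d\nu_0$ with
$$\omega_A(\lambda)=\prod_Pq^{-|m_P|/2}C(\lambda_P)\prod_{m_e>0}(1-A^{2m_e}z_e^2)(1-A^{2m_e}z_e^{-2}).$$
By Theorem \ref{product:teo}, this function is continuous and nowhere zero on $\D\times\Lambda(\cP)$ and holomorphic in $A$. It is invariant under $\lambda\mapsto\tilde\lambda$, positive for real $A^2$, and equal to $1$ at $A=0$. We take the square root with $\omega_0^{1/2}=1$ and define
$$(J_A\alpha)(\lambda)=\omega_A^{1/2}(\lambda)\,\Phi_\lambda\alpha.$$

\subsection{Behaviour at the origin}
We prove parts (1)--(3) of Proposition \ref{J:prop}. Put a multicurve $\gamma$ in minimal position with $\cP$, and let $n=m(\gamma)$. Then $\Phi_\lambda\gamma=0$ unless $n_e-m_e=2k_e\geqslant0$ for all $e$.

Let $G_e$ be the matrix $[\tilde uv,u'v]$, indexed by the cup diagrams $u,u'$ of $W_{\lambda_e}(n_e)$. The diagram $u^*u'$ has at most $k_e$ contractible loops, with equality only if $u=u'$. So $\Delta^{-k_e}G_e$ is a polynomial in $\Delta^{-1}=q/(1+q^2)$ and $z_e^{\pm1}$ that equals the identity at $A=0$. By Lemma \ref{simple:lemma} it is invertible for all $A\in\D$ and $|z_e|=1$. Expanding the contractions gives
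\begin{equation}\label{expand:eq}
\Phi_\lambda\gamma=\sum_{(u_e,u_e')}\ \prod_e(G_e^{-1})_{u_e'u_e}\prod_P\lead(\gamma_P^{\rm cap}),
\end{equation}
where $\gamma_P^{\rm cap}$ is obtained by attaching $u_e^*$ on one side of each $e$ and $u_e'^{\vee}$ on the other.

There are $2\sum k_e$ caps in all. By minimality, each contractible loop of a diagram $\gamma_P^{\rm cap}$ contains at least two of them, so there are at most $\sum k_e$ such loops. Hence \eqref{expand:eq} extends continuously to $\D\times\Lambda(\cP)$ and is holomorphic in $A$. For $m=n$ it equals $\prod_{n_e>0}z_e^{\tau_e}\prod_{n_e=0}(z_e+z_e^{-1})^{\tau_e}$, if twists are measured from the diagrams $Y_m$. This proves (1). As \eqref{expand:eq} is a rational function of $\Delta$ and $z$ with real coefficients, the complex conjugate of $\Phi_\lambda\gamma$ is $\Phi_{\tilde\lambda}\gamma$ for real $A^2$. With Theorem \ref{plancherel:teo} this proves (3).

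A term of \eqref{expand:eq} survives at $A=0$ exactly when $u_e=u_e'$ for all $e$ and every cap lies on a contractible loop with exactly two caps. Such a loop determines a rectangle in a pair of pants, bounded by two arcs of $\gamma$ and the two intervals spanned by the caps. Since $u_e=u_e'$, the rectangles fit together into annuli, each bounded by two components of $\gamma$.

So the surviving terms correspond to the non-crossing partial pairings of parallel components that cross $\cP$, with no unpaired component between two paired ones. Each term contributes the product of leading terms of the multicurve left unpaired. Among $j$ parallel copies, the number of such pairings that leave $i$ unpaired is the coefficient of $S_i(x)$ in $x^j$. Hence $J_0\gamma$ is obtained by expanding $\gamma$ in the basis $\{S_{\gamma'}\}$ and replacing each $S_{\gamma'}$ by $\delta_{\gamma'}$. This proves (2).

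\subsection{Boundedness}
It remains to prove (4). By the choice of $\cP$, we may assume that $\varphi$ is supported in the interior of the surface $F$ obtained by cutting $\Sigma$ along some $e_0\in\cP$. Call its boundary circles $e_+$ and $e_-$. Let $V$ be the skein module of $F$ with one point of colour $a$ on each of them.

Spines of $F$ with these two legs are dual to triangulations with one vertex on each boundary circle. Any two are related by flips \cite{H}, so their norms are equivalent uniformly in $a$. Fix one such norm $\|\cdot\|$. Then $\|\psi\beta\|\lesssim\|\beta\|$ for every homeomorphism $\psi$ of $F$ that fixes the two coloured points.

Below, $e$ runs over $e_\pm$ and the interior curves of $\cP$. Given $n=(n_e)$ with $n_{e_\pm}=a$, let $V_n\subset V$ be spanned by the diagrams that meet each interior curve $e$ at most $n_e$ times. It is invariant under the commuting operators $L_e,R_e$.

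\begin{lemma}\label{calculus:lemma}
If $p$ is a polynomial in all the $L_e,R_e$ and $\beta\in V_n$, then $\|p\beta\|\lesssim\|\beta\|\sup|p|$, where the supremum is over $\prod_e\Lambda_{\leqslant n_e}$. The constant is independent of $a$, $n$ and $p$.
\end{lemma}
\begin{proof}
Suppose first that $p$ involves a single curve $e$. Since $e$ does not separate $\Sigma$, its two sides can be joined by disjoint arcs to the vertices on $e_+$ and $e_-$; one of the arcs is trivial if $e=e_\pm$. So some triangulation contains an annulus made of two triangles with core $e$. For the dual spine, $V$ is an orthogonal sum of spaces $\cT((a'),(b'))$, indexed by the colourings of the edges outside the cycle along $e$. The operators $L_e,R_e$ act on each summand as $L,R$. The components of $\beta$ factor through at most $n_e$ points, so their transforms are supported in $\Lambda_{\leqslant n_e}$. Proposition \ref{riesz:prop} gives the bound.

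By Lemma \ref{simple:lemma} we obtain commuting unital representations of the algebras $C(\Lambda_{\leqslant n_e})$ on the completion of $V_n$, each of norm $\lesssim1$. We now argue as in \cite{W}. The product of the unitary groups of these algebras is abelian, and acts by operators of norm $\lesssim1$. Averaging the hermitian product with an invariant mean gives a uniformly equivalent Hilbert norm for which this group acts unitarily. For the new norm the representations are commuting $*$-homomorphisms. They therefore combine to a contractive representation of $C(\prod_e\Lambda_{\leqslant n_e})$.
\end{proof}

By Theorem \ref{plancherel:teo}, $\langle\alpha,p\beta\rangle=\int p\,[\tilde\Phi_\lambda\alpha,\Phi_\lambda\beta]\,d\nu$. Lemmas \ref{calculus:lemma} and \ref{simple:lemma} thus bound the total variation:
$$\int\big|[\tilde\Phi_\lambda\alpha,\Phi_\lambda\beta]\big|\,d|\nu|\lesssim\|\alpha\|\,\|\beta\|.$$
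Take $\alpha=\psi\beta$, where $\psi$ is a reflection of $F$ that preserves every pair of pants and each of its boundary circles, and fixes the coloured points. On a pair of pants, the uniqueness of $\Phi_\lambda$ shows that $\tilde\Phi_\lambda\psi$ is a multiple of $\Phi_\lambda$. The multiple is a monomial in $z$, because $\psi Y_m$ differs from $Y_m$ by twists. Let $\Theta$ be the set of labels with $m_{e_+}=m_{e_-}=a$. On $\Theta$ the vector $\Phi_\lambda\beta$ is a multiple of $v\otimes v$, and we treat it as a number. We obtain
\begin{equation}\label{bessel:eq}
\int_\Theta|\Phi_\lambda\beta|^2\,d|\nu|\lesssim\|\beta\|^2.
\end{equation}

Let $f$ be a continuous function of $(\lambda_{e_+},\lambda_{e_-})$ supported on $\Lambda_a^2$. Approximate it uniformly on $\Lambda_{\leqslant a}^2$ by polynomials in $L_{e_\pm},R_{e_\pm}$. By Lemma \ref{calculus:lemma} these converge in norm to an operator $M_f$ on the completion of $V$, which commutes with $\varphi$. We have
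$$\int|f\,\Phi_\lambda\beta|^2\,d|\nu|\lesssim\|M_f\beta\|^2\lesssim\int|f\,\Phi_\lambda\beta|^2\,d|\nu|.$$
The first inequality is a limit of \eqref{bessel:eq}. For the second, apply Cauchy--Schwarz to $\langle\alpha,M_f\beta\rangle=\int f\,\Phi_{\tilde\lambda}\alpha\,\Phi_\lambda\beta\,d\nu$, and use \eqref{bessel:eq} for $\alpha$ and then \eqref{dual:eq}. Since $\|M_f\varphi\beta\|=\|\varphi M_f\beta\|\lesssim\|M_f\beta\|$, we get
$$\int|f\,\Phi_\lambda\varphi\beta|^2\,d|\nu|\lesssim\int|f\,\Phi_\lambda\beta|^2\,d|\nu|,$$
with a constant independent of $f$ and $a$. The integrals over the interior labels depend continuously on $(\lambda_{e_+},\lambda_{e_-})$. Concentrating $f$ at a point $(\lambda_0,\lambda_0)\in\Lambda_a^2$ therefore gives
\begin{equation}\label{fibre:eq}
\int|\Phi_\lambda\varphi\beta|^2\,d|\nu_{\lambda_0}|\lesssim\int|\Phi_\lambda\beta|^2\,d|\nu_{\lambda_0}|.
\end{equation}
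Here $\lambda_{e_\pm}=\lambda_0$ and $d\nu_{\lambda_0}=\prod_PC(\lambda_P)\prod_{e\neq e_\pm}d\mu(\lambda_e)$. The constant does not depend on $\lambda_0$.

Finally, let $\alpha\in K_A(\Sigma)$, and cut it along $e_0$ into a sum $\alpha'$ of skeins in $F$. For fixed $\lambda_0=(a,z)$, expand the contraction along $e_0$ as in \eqref{expand:eq}. This gives $\Phi_\lambda\alpha=\Phi_\lambda\beta$ for all values of the other labels, where
$$\beta=\sum(G_{e_0}^{-1})_{u'u}\,(f_au^*\otimes f_au'^{\vee})\,\alpha'\in V.$$
The same operation turns $\varphi\alpha$ into $\varphi\beta$. So \eqref{fibre:eq} holds with $\alpha$ in place of $\beta$. Integrating against $d|\mu|(\lambda_0)$ gives $\|J_A\varphi\alpha\|^2\lesssim\|J_A\alpha\|^2$, which completes the proof of Proposition \ref{J:prop}. \qed

\section{The real segment and the unit circle}\label{last:sec}
We prove the two remaining statements of the introduction.

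\subsection{Proof of Corollary \ref{path:cor}}
For real $A$ near $-1$, the $h$-th term of \eqref{YM:eq} is $O(h^{2-2g})$ uniformly in $A$ \cite[Sections 4 and 5]{BFK}. So $\YM(\gamma\gamma')$ is continuous on $[-1,0)$. At $A=-1$ a multicurve defines a real trace function on $X$, and $\YM$ is integration against the suitably normalized symplectic measure \cite[Section 5]{BFK}. These functions are linearly independent \cite[Theorem 1.1]{ChM}, and their span is dense in $L^2(X)$ by the Stone--Weierstrass theorem.

Together with Proposition \ref{J:prop} and Corollary \ref{pos:cor}, this shows that the Gram matrix $\YM(S_\gamma S_{\gamma'})$ extends to a positive definite matrix for all $A\in[-1,0]$. Its entries are continuous on $[-1,0]$ and analytic on $(-1,0]$, and it is the identity at $A=0$. Enumerate $\cM$, apply the Gram--Schmidt process to $\{S_\gamma\}$, and let $\rho_A'$ be the action in the resulting orthonormal basis. Each matrix entry involves finitely many Gram entries, so it has the same regularity. For unitary operators, continuity of the entries implies strong continuity. \qed

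\subsection{Proof of Proposition \ref{sharp:prop}}
Colour the boundary curves of a connected surface $F$. By the disc rule, the resulting skein has trace $\Delta_h^{\chi(F)}$ if all colours equal $h$, and trace zero otherwise. Let $\gamma,\gamma'$ be disjoint curves whose union does not separate $\Sigma$. Lemma \ref{glue:lemma} gives
$$\YM(\emptyset)=Z:=\sum_{h\geqslant0}\Delta_h^{2-2g},\qquad\YM(S_2(\gamma))=\YM(S_2(\gamma)S_2(\gamma'))=Z-1.$$

In $\rho_0$ the invariant vectors form a line, and a vector fixed by the stabilizer of $\gamma$ is supported on the multiples of $\gamma$. So vectors fixed by the stabilizers of $\gamma$ and of $\gamma'$ become orthogonal once projected off that line. In $\rho_A$, the projections of $J_AS_2(\gamma)$ and $J_AS_2(\gamma')$ off the invariant vector $J_A\emptyset$ have scalar product $(Z-1)-(Z-1)^2/Z=1-1/Z$. This is positive for real $A^2\neq0$, so $\rho_A$ is not isometric to $\rho_0$.

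For the second statement, $\YM(\gamma^2)/\YM(\emptyset)=2-1/Z$ and
$$Z=(A^2-A^{-2})^{2g-2}\sum_{n\geqslant1}\left(\frac{A^{4n}}{(1-A^{4n})^2}\right)^{g-1}.$$
Let $A=sA_0$ with $s\uparrow1$, where $A_0^4$ is a root of unity of order $l\geqslant2$. The terms with $l\mid n$ are positive, and the first of them has order $(1-s)^{2-2g}$. The other terms have total modulus $O((1-s)^{-1})$. So $1/Z$ has radial limit zero at a dense set of points of the circle. A meromorphic continuation of $1/Z$ across an arc would therefore vanish identically, whereas $Z(0)=1$. \qed

\begin{thebibliography}{99}

\bibitem{BR1} E. Buffenoir, Ph. Roche, \emph{Harmonic analysis on the quantum Lorentz group}, arXiv:q-alg/9710022.

\bibitem{BR2} E. Buffenoir, Ph. Roche, \emph{Tensor products of principal unitary representations of quantum Lorentz group and Askey--Wilson polynomials}, arXiv:math/9910147.

\bibitem{BFK} D. Bullock, C. Frohman, J. Kania-Bartoszy\'nska, \emph{The Yang--Mills measure in the Kauffman bracket skein module}, Comment. Math. Helv. 78 (2003); arXiv:math/0005218.

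\bibitem{ChM} L. Charles, J. March\'e, \emph{Multicurves and regular functions on the representation variety of a surface in $\SU(2)$}, Comment. Math. Helv. 87 (2012); arXiv:0901.3064.

\bibitem{CM} F. Costantino, B. Martelli, \emph{An analytic family of representations for the mapping class group of punctured surfaces}, Geom. Topol. 18 (2014), 1485--1538. Numbering as in arXiv:1210.2666.

\bibitem{DS} R. Detcherry, R. Santharoubane, \emph{An embedding of skein algebras of surfaces into localized quantum tori from Dehn--Thurston coordinates}, Geom. Topol. 29 (2025).

\bibitem{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FG} C. Frohman, R. Gelca, \emph{Skein modules and the noncommutative torus}, Trans. Amer. Math. Soc. 352 (2000); arXiv:math/9806107.

\bibitem{FK} C. Frohman, J. Kania-Bartoszy\'nska, \emph{The quantum content of the normal surfaces in a three-manifold}, J. Knot Theory Ramifications 17 (2008).

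\bibitem{GRRY} A. Gadde, L. Rastelli, S. Razamat, W. Yan, \emph{The 4d superconformal index from $q$-deformed 2d Yang--Mills}, Phys. Rev. Lett. 106 (2011).

\bibitem{GT} D. Gaiotto, J. Teschner, \emph{Schur quantization and complex Chern--Simons theory}, arXiv:2406.09171.

\bibitem{GKL} D. Gang, E. Koh, K. Lee, \emph{Line operator index on $S^1\times S^3$}, J. High Energy Phys. (2012).

\bibitem{GL} J. Graham, G. Lehrer, \emph{The representation theory of affine Temperley--Lieb algebras}, Enseign. Math. 44 (1998).

\bibitem{H} A. Hatcher, \emph{On triangulations of surfaces}, Topology Appl. 40 (1991).

\bibitem{KR} A. Kirillov, N. Reshetikhin, \emph{Representations of the algebra $U_q(sl(2))$, $q$-orthogonal polynomials and invariants of links}, in: Infinite-dimensional Lie algebras and groups, World Scientific, 1989.

\bibitem{MS} A. Morin-Duchesne, Y. Saint-Aubin, \emph{A homomorphism between link and XXZ modules over the periodic Temperley--Lieb algebra}, J. Phys. A 46 (2013).

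\bibitem{TW} Y. Tachikawa, N. Watanabe, \emph{On skein relations in class S theories}, arXiv:1504.00121.

\bibitem{VY} C. Voigt, R. Yuncken, \emph{The Plancherel formula for complex semisimple quantum groups}, arXiv:1906.02672.

\bibitem{W} J. Wermer, \emph{Commuting spectral measures on Hilbert space}, Pacific J. Math. 4 (1954).

\end{thebibliography}

\end{document}
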